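# The Kashiwara–Vergne and double shuffle Lie algebras are defined by convergent relations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Schneps showed that the double shuffle Lie algebra $\mathfrak{ds}$ embeds in the Kashiwara–Vergne Lie algebra $\mathfrak{krv}$. We obtain the Kashiwara–Vergne equations from much weaker hypotheses, which are also necessary. For a Lie polynomial, it suffices to assume Hoffman's relation and the convergent stuffle relations with one factor of depth one. It also suffices to assume the stuffle relations with the single letter $y$. We prove the corresponding statements for group-like series. It follows that the finite double shuffle relations and Hoffman's relation imply all the regularized double shuffle relations.

## §1. Background and main statements

Put $A=\mathbb Q\langle x,y\rangle\supset{\rm Lie}[x,y]$ and $z=-x-y$. We write $(a|w)$ for the coefficient of the word $w$ in $a\in A$, and
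$$a=(a|1)+a_xx+a_yy=(a|1)+xa^x+ya^y .$$
The *depth* of a word is its degree in $y$. A *$y$-word* is a word in the letters $y_k=x^{k-1}y$, $k\ge1$. It is *convergent* if it begins with $x$. The stuffle product of $y$-words has unit $1$ and satisfies
$$y_ku*y_lv=y_k(u*y_lv)+y_l(y_ku*v)+y_{k+l}(u*v).$$

**Definition of $\mathfrak{ds}$.** This is the span of the homogeneous Lie polynomials $f$ of degree $\ge3$ such that $(f|u*v)=0$ whenever $u,v$ are non-empty $y$-words, not both powers of $y$. By [10] it is closed under the Poisson bracket, which is determined by $D_{\{f,f'\}}=[D_f,D_{f'}]$. Here $D_f$ is the derivation $x\mapsto0$, $y\mapsto[y,f]$.

**Definition of $\mathfrak{krv}$.** Let $tr$ be the projection of $A$ onto the space of cyclic words, and put $T_n=tr\big((x+y)^n-x^n-y^n\big)$. For homogeneous Lie polynomials $g,h$ of degree $n\ge3$, let $D_{g,h}$ be the derivation $x\mapsto[x,h]$, $y\mapsto[y,g]$. The Lie algebra $\mathfrak{krv}$ of [2], in degrees $\ge 3$, is spanned by the $D_{g,h}$ such that
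$$[x,h]+[y,g]=0,\qquad tr(h_xx+g_yy)\in\mathbb Q\,T_n.\tag{1}$$

Completing the argument of [12], Schneps proved in [13] that $f\mapsto D_{g,h}$, with $g=f(z,-y)$, embeds $\mathfrak{ds}$ in $\mathfrak{krv}$. Other proofs are due to Enriquez and Furusho [5], Kawamura (see the introduction of [9]) and Ren [11]. The strongest result we know is that of Kawamura and Maesaka [9]. They show that the Kashiwara–Vergne equations are equivalent to the full family of regularized stuffle relations with one factor of depth one, which is condition (c) below. Howarth and Ren [7] have a related result for the symmetric part of $\mathfrak{krv}$.

We show that the divergent words can be dropped from this family, and that alternatively all the letters $y_k$ with $k\ge2$ can be dropped.

**Theorem 1.** *Let $f$ be a homogeneous Lie polynomial of degree $n\ge3$, and put $g=f(z,-y)$. The following are equivalent.*

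*(a) $(f|y_k*w)=0$ for all $k\ge1$ and all convergent words $w$.*

*(b) $(f|y*w)=0$ for all $y$-words $w$ that are not powers of $y$.*

*(c) $(f|y_k*w)=0$ for all $k\ge1$ and all non-empty $y$-words $w$, unless $y_k$ and $w$ are both powers of $y$.*

*(d) There is a Lie polynomial $h$ such that $D_{g,h}\in\mathfrak{krv}$.*

*These polynomials span a Lie algebra under the Poisson bracket. It contains $\mathfrak{ds}$, and $f\mapsto D_{g,h}$ is an isomorphism from it onto $\mathfrak{krv}$.*

Since $f$ is Lie, the case $k=1$ of (a) is Hoffman's relation $(f\,|\,y*w-y\,ш\,w)=0$, where $ш$ is the shuffle product. So (a) involves only coefficients of convergent words.

For the group version, let $R$ be a commutative $\mathbb Q$-algebra, and let $F\in R\langle\langle x,y\rangle\rangle$ be group-like with $(F|x)=(F|y)=0$. Put
$$F_*=\exp\Big(\sum_{k\ge2}\frac{(-1)^{k-1}}{k}(F|y_k)\,y^k\Big)F.$$
The *regularized double shuffle relations* say that $(F_*|u*v)=(F_*|u)(F_*|v)$ for all $y$-words $u,v$. They hold for the generating series of the shuffle-regularized real multiple zeta values [8], [10].

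**Theorem 2.** *For such a series $F$, the following are equivalent.*

*(A) $(F|y_k*w)=(F|y_k)(F|w)$ for all $k\ge1$ and all convergent words $w$.*

*(B) $(F_*|y*w)=0$ for all $y$-words $w$.*

*(C) $(F_*|y_k*w)=(F_*|y_k)(F_*|w)$ for all $k\ge1$ and all $y$-words $w$.*

By the main theorem of [9], condition (C) characterizes the solutions of the Kashiwara–Vergne problem. Hence so does (B), which is just the formula of [8] comparing the shuffle and stuffle regularizations.

**Corollary.** *Suppose that $(F|u*v)=(F|u)(F|v)$ whenever $v$ is convergent and $u$ is convergent or equal to $y$. Then $F$ satisfies all the regularized double shuffle relations. Likewise, $\mathfrak{ds}$ is defined by the equations $(f|u*v)=0$ for these pairs $u,v$ alone.*

**Remark.** Computations going back to Minh and Petitot [6] led to the conjecture that the finite double shuffle relations and Hoffman's relation give all relations among multiple zeta values (see [3], §2.5). The Corollary shows that, in the shuffle algebra of convergent words, they generate the same ideal as the regularized relations. We know of no earlier proof of this. We do not prove that $\mathfrak{ds}=\mathfrak{krv}$. By the results above, that equality is equivalent to deducing the remaining convergent stuffle relations from (a).

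The equivalence of (c) and (d) is the infinitesimal form of the theorem of [9], and is recovered along the way. The new implications are those starting from (a), (b), (A) and (B). They rest on Lemmas 4–6 below, while Lemmas 1–3 are preparatory. The proof uses neither mould theory nor the embedding theorems just cited.

## §2. Six lemmas and the proof of Theorem 1

Let $\partial_x$ be the derivation $x\mapsto1$, $y\mapsto0$, and define $\partial_y$ symmetrically. Both kill Lie polynomials of degree $\ge2$. We write $\overleftarrow a$ for $a$ read backwards, so that $\overleftarrow a=(-1)^{n-1}a$ if $a$ is Lie of degree $n$.

For a word $w$, let $\mu(w)$ be the sum of the words obtained by replacing one factor $xx$ by $x$, or one factor $yy$ by $y$. This is the reduced coaction, which comes from the Turaev cobracket (see [1], [7]). Put
$$E(a)=\mu(a)+a^y+a_x,\qquad E'(a)=\mu(a)+a^x+a_y,\qquad L(a)=\mu(a)+a^y.$$
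Then
$$\mu(yax)=yE(a)x,\qquad \mu(xay)=xE'(a)y.\tag{2}$$
We encode the depth $d$ part of $a$ by
$$a^{[d]}(v_0,\dots,v_d)=\sum(a\,|\,x^{i_0}y\cdots yx^{i_d})\,v_0^{i_0}\cdots v_d^{i_d}.$$
If $\partial_xa=0$, each $a^{[d]}$ is invariant under simultaneous translation of its variables.

**Lemma 1.** *Let $f$ be a polynomial or a power series with $\partial_xf=0$, and put $\psi=f(x,-y)$. For $d\ge0$,*
$$(E\psi)^{[d]}(v_0-t,\dots,v_{d-1}-t,-t)=(-1)^{d+1}\sum_{k,k_1,\dots,k_d\ge1}(f\,|\,y_k*y_{k_1}\cdots y_{k_d})\,t^{k-1}v_0^{k_1-1}\cdots v_{d-1}^{k_d-1}.\tag{3}$$
*In particular, conditions (a), (b), (c) of Theorem 1 are respectively equivalent to*
$$E\psi\in yA+\mathbb Qx^{n-1},\qquad E\psi\in Ax+\mathbb Qy^{n-1},\qquad E\psi\in\mathbb Qx^{n-1}+\mathbb Qy^{n-1}.\tag{4}$$

Proof. Each $x$ in a word is followed by $x$, by $y$, or by nothing. Since $\partial_x\psi=0$, the sum of $\psi_x$ and the contractions $xx\to x$ is therefore minus the sum of the contractions $xy\to y$. The rest of $E\psi$ consists of $\psi^y$ and the contractions $yy\to y$. Thus
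$$(E\psi)^{[d]}=\sum_{i=0}^{d}\psi^{[d+1]}(v_0,\dots,v_{i-1},0,v_i,\dots,v_d)-\sum_{i=0}^{d-1}\frac{\psi^{[d]}-\psi^{[d]}|_{v_i=0}}{v_i}.$$
Make the substitution in (3), and translate all arguments of $\psi$ by $t$. The first sum now inserts $t$ in all possible ways into $(v_0,\dots,v_{d-1})$. The second takes the divided difference between each $v_i$ and $t$. These generate the terms of depth $d+1$ and of depth $d$ in the stuffle product. Replacing $\psi$ by $f$ gives the sign in (3).

Condition (a) says that (3) is independent of $v_0$ for $d\ge1$. Condition (b) says that it is constant at $t=0$, and (c) says that it is constant for $d\ge1$. This gives (4). $\square$

The last condition in (4) is a form of the reduced coaction equation studied in [7]. The next lemma is the classical depth two argument.

**Lemma 2.** *If $f$ satisfies (a) and $n$ is even, then $\gamma=(f|y_n)$ is zero.*

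Proof. Put $\phi(a,b)=f^{[2]}(a,b,0)$, which is homogeneous of even degree $n-2$. As $*$ is commutative, (a) contains all the relations $(f|y_k*y_l)=0$ with $k+l=n$. As $f$ is Lie, $f^{[2]}$ is an antisymmetric function of $v_0-v_1$ and $v_1-v_2$. Hence
$$\phi(a,b)+\phi(b,a)+\gamma\sum_{i+j=n-2}a^ib^j=0,\qquad \phi(a+b,a)+\phi(a+b,b)=0.$$
The second equation at $(1,-1)$ gives $\phi(0,1)=0$. The two equations at $(1,0)$ then give $\phi(1,0)=-\gamma$ and $\phi(1,1)=\gamma$. The first at $(1,1)$ gives $(n+1)\gamma=0$. $\square$

Let $\beta$ be the involutive automorphism of $A$ that exchanges $x$ and $z$ and fixes $y$.

**Lemma 3.** *If $\psi$ is Lie of degree $\ge2$ and $g=\beta(\psi)$, then $\beta(E\psi)=L(g)$.*

Proof. On a product of linear forms, $\mu$ contracts adjacent factors by the bilinear rule $xx\to x$, $yy\to y$, $xy\to0$, $yx\to0$. So $\beta\mu\beta$ is given by the rule $xx\to-x$, $yy\to y$, $xy\to-y$, $yx\to-y$. Therefore $\mu-\beta\mu\beta$ deletes each $x$ once for each of its neighbours, that is,
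$$(\mu-\beta\mu\beta)(g)=2\partial_xg-g^x-g_x.$$
Hence $\beta(\mu\psi)=\mu g+g^x+g_x$. To this we add $\beta(\psi^y)=g^y-g^x$ and $\beta(\psi_x)=-g_x$. $\square$

The operator $\mu$ also acts on cyclic words, by contracting cyclically adjacent equal letters. For a cyclic word $H$, let $\delta_yH$ be the sum, over the occurrences of $y$, of the word obtained by deleting that occurrence and reading from the next letter. Define $\delta_xH$ similarly. In degrees $\ge3$ we have
$$[x,\delta_xH]+[y,\delta_yH]=0,\qquad (\delta_yH)^y=(\delta_yH)_y,\tag{5}$$
$$\mu H=tr\big((\delta_xH)_xx+(\delta_yH)_yy\big),\qquad \delta_y(\mu H)=L(\delta_yH).\tag{6}$$
Indeed, $x\delta_xH+y\delta_yH$ and $(\delta_xH)x+(\delta_yH)y$ both equal the sum of the rotations of $H$. Both $(\delta_yH)^y$ and $(\delta_yH)_y$ equal the sum of the words left after removing a factor $yy$, and likewise for $x$. This proves the first three identities. For the last, the letter deleted from $\mu H$ is either the contracted one, giving $(\delta_yH)^y$, or another one, giving $\mu(\delta_yH)$.

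The description of special derivations by such cyclic derivatives goes back to Drinfeld [4]. We need an approximate version of it. Note that $yA+Ay$ is spanned by the words that begin or end with $y$.

**Lemma 4.** *Let $g$ be Lie of degree $n\ge3$, with depth components $g^{(d)}$, and put*
$$H=\sum_d\frac{tr(y\,g^{(d)})}{d+1}.$$
*(i) $\partial_yH=0$, and $\delta_xH$ is a Lie polynomial.*

*(ii) If $g^y=g_y$, then $g=\delta_yH$.*

*(iii) If $g^y-g_y\in yA+Ay$, then $g=\delta_yH+[y,m]$ for a Lie polynomial $m\in yA+Ay$ of degree $n-1$.*

Proof. The first claim follows from $tr(g^{(d)})=0$ and $\partial_yg^{(d)}=0$. For the rest we may assume $g=g^{(d)}$.

Extend $ad$ multiplicatively to $A$. Induction on brackets shows that the derivation $x\mapsto0$, $y\mapsto r$ sends $g$ to $ad(g_y)(r)$. Taking $r=y$ gives $ad(g_y)(y)=d\,g$.

Now take $r$ to be a new letter. The same derivation sends $tr(yg)$ to
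$$tr(rg)+tr\big(y\,ad(g_y)(r)\big)=tr\big(r\,(g+ad(g^y)(y))\big),$$
because $(-1)^{n-1}\overleftarrow{g_y}=g^y$. It also sends $H$ to $tr(r\,\delta_yH)$. Arguing in the same way for $x$, we get
$$\delta_yH=g+\frac{ad(g^y-g_y)(y)}{d+1},\qquad \delta_xH=\frac{ad(g^x)(y)}{d+1}.$$
This proves (i) and (ii).

For any word $w$ we have $ad(wy)(y)=0$ and $ad(yw)(y)=[y,ad(w)(y)]$. So in case (iii), $g=\delta_yH+[y,m]$ with $m$ Lie. By (5),
$$g^y-g_y=[y,m]^y-[y,m]_y=2m-m^yy-ym_y,$$
whence $m\in yA+Ay$. $\square$

Let $\mathcal T$ be the space of polynomials that are killed by $\partial_y$ and all of whose words contain $x$. It contains the Lie polynomials of degree $\ge2$.

**Lemma 5.** *Let $m\in\mathcal T\cap(yA+Ay)$ be homogeneous, and put $r=[y,m]$. Then $L(r)\in yA+Ay$. If $L(r)\in yA$, then $r=0$.*

Proof. We first show that $\mathcal T\cap(yA+Ay)\subset[y,\mathcal T]$. For fixed $p\ge1$, encode $y^{i_0}x\cdots xy^{i_p}$ by $\lambda_0^{i_0}\cdots\lambda_p^{i_p}$. An element of $\mathcal T\cap(yA+Ay)$ gives a translation-invariant polynomial that vanishes when $\lambda_0=\lambda_p=0$. This polynomial is therefore divisible by $\lambda_0-\lambda_p$, with translation-invariant quotient. Since multiplication by $\lambda_0-\lambda_p$ is $ad(y)$, the inclusion follows.

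Suppose $r\ne0$. Applying the inclusion repeatedly, we can write $r=ad(y)^k(q)$, where $k\ge2$ and $q\in\mathcal T$ contains a word $w$ that begins and ends with $x$.

For $a$ without constant term, $\mu(ya)=y\mu(a)+ya^y$ and $\mu(ay)=\mu(a)y+a_yy$. These give $L([y,a])=[y,L(a)]+a_xx$. By induction on $k$,
$$L(r)\equiv(-1)^{k-1}\big(q_xx-L(q)y\big)y^{k-1}\pmod{yA}.$$
As $k\ge2$, we get $L(r)\in yA+Ay$. The coefficient of $wy^{k-1}$ in $L(r)$ is $\pm(q|w)\ne0$, so $L(r)\notin yA$. $\square$

The last lemma is the main step. It says that the divergence condition need only be checked on cyclic words containing the factor $xyx$.

**Lemma 6.** *Let $n\ge3$, and let $H$ be a combination of cyclic words of degree $n+1$, each involving both letters, with $\partial_yH=0$. Let $\kappa\in\mathbb Q$ and $K=\mu H-\kappa T_n$. If no cyclic word in $K$ contains the factor $xyx$, then $K=0$.*

Proof. *Step 1: an equation satisfied by $K$.* The cyclic words containing $x$ are the non-empty cyclic words in the letters $b_k=y^kx$, $k\ge0$. Put $b_{-1}=-1$ and $b_k=0$ for $k<-1$. On the free algebra on $b_0,b_1,\dots$, consider the derivations
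$$\partial(b_k)=kb_{k-1},\qquad p_1(b_k)=b_{k-1},\qquad p_2(b_k)=b_{k-2}.$$
Checking on generators gives $[p_1,\partial]=p_2$ and $[p_1,p_2]=0$. On cyclic words of degree $\ge2$ in $x,y$ that contain $x$, we have $\partial_y=\partial$ and $\mu=\partial-p_1$. Put
$$Q=p_1\partial+p_2=2p_1\partial-\partial p_1.$$
Since $\partial H=0$, we have $\mu H=-p_1H$ and $\partial p_1H=-p_2H$. So $Q(\mu H)=[p_1,p_2]H=0$.

Next let $U_j=tr\big((x+y)^j-y^j\big)$. For $j\ge2$ we have $\partial U_j=\mu U_j=jU_{j-1}$, so $p_1U_j=0$. Hence $QU_n=0$. Also $Q\,tr(x^n)=0$, and therefore
$$QK=0.$$

*Step 2: reduction to two variables.* Suppose $K\neq0$. Its words involve both $x$ and $y$ and avoid $b_1$, so its lowest depth $d$ is at least $2$. The words of that depth have $p=n-d$ letters $b_k$, and all other words of $K$ have fewer.

In the depth $d$ part of $K$, replace each cyclic word by the sum of its $p$ rotations, and then replace $b_{k_1}\cdots b_{k_p}$ by $\lambda_1^{k_1}\cdots\lambda_p^{k_p}$. We obtain a non-zero, cyclically invariant, homogeneous polynomial $P$ of degree $d$ in which no exponent equals $1$. Let $\nabla_iP=(P-P|_{\lambda_i=0})/\lambda_i$. The part of $QK=0$ with $p$ letters reads
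$$Q_0P=0,\qquad\text{where}\quad Q_0=\Big(\sum_i\nabla_i\Big)\Big(\sum_i\frac{\partial}{\partial\lambda_i}\Big)+\sum_i\nabla_i^2.$$

Call the set of variables in a monomial its support. Choose a support $S$ of maximal size among the monomials of $P$. If $|S|=1$, then $P$ is a non-zero multiple of $\sum\lambda_i^d$. This is impossible, because $Q_0\sum\lambda_i^d=(d+1)\sum\lambda_i^{d-2}\ne0$.

So $S$ contains two variables $\lambda,\lambda'$. Let $P_S$ be the part of $P$ with support $S$. Since $Q_0$ never enlarges supports, $Q_0P_S$ has no monomial with support $S$.

Regard $P_S$ as a polynomial in the variables of $S$ other than $\lambda,\lambda'$. Let $M$ be its lexicographically largest monomial, with $M=1$ if $|S|=2$. Write the coefficient of $M$ as
$$P_0=\sum_{i=0}^mc_i\,\lambda^{m-i}\lambda'^{\,i}\ne0 .$$
Here $c_i=0$ unless $2\le i\le m-2$, so $m\ge4$. The terms of $Q_0$ that act on the other variables lower their exponents. Hence the coefficient of $M$ in $Q_0P_S$ is $Q_0P_0$, and $Q_0P_0$ has no monomial divisible by $\lambda\lambda'$. Explicitly,
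$$(m-i+2)c_{i-1}+mc_i+(i+2)c_{i+1}=0\qquad(2\le i\le m-2).\tag{7}$$

*Step 3: solving the recursion.* Put $c_i=(-1)^i\binom{m+2}{i+1}a_i$ for $1\le i\le m-1$. Then $a_1=a_{m-1}=0$, and (7) becomes
$$(i+1)a_{i-1}-ma_i+(m+1-i)a_{i+1}=0.\tag{8}$$
Define $a_0$ and $a_m$ so that (8) also holds for $i=1$ and $i=m-1$.

Let $e_i=a_{i+1}-2a_i+a_{i-1}$ for $1\le i\le m-1$. The difference of two consecutive equations (8) is $(m-i)e_{i+1}=(i+1)e_i$. Hence $e_i=e/\binom mi$ for a constant $e$. The two extreme equations (8) give
$$(m-2)a_2=-2e_1,\qquad(m-2)a_{m-2}=-2e_{m-1}.$$
If $e=0$, then $a_1=a_2=0$ and (8) forces $P_0=0$. So $e\ne0$. The telescoping sum $\sum_{i=2}^{m-2}e_i=-a_2-a_{m-2}$ now gives
$$\sum_{i=2}^{m-2}\binom mi^{-1}=\frac4{m(m-2)}.$$
For $m=4,5,6$, the left side is $\frac16,\frac15,\frac{11}{60}$, while the right side is $\frac12,\frac4{15},\frac16$. For $m\ge7$, the four terms $i=2,3,m-3,m-2$ already add up to
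$$\frac{4(m+1)}{m(m-1)(m-2)}>\frac4{m(m-2)}.$$
This contradiction shows that $K=0$. $\square$

**Proof of Theorem 1.** Put $\psi=f(x,-y)$, so that $g=\beta(\psi)$. Let $c=(\psi|x^{n-1}y)$, and let $H$ be as in Lemma 4. Clearly (c) implies (a) and (b).

*(a) implies (c) and (d).* By Lemma 2, either $n$ is odd or $c=0$. The coefficient of $x^{n-1}$ in $E\psi$ is therefore $(\psi|yx^{n-1})=(-1)^{n-1}c=c$. By Lemmas 1 and 3,
$$L(g)-c(x+y)^{n-1}\in yA.\tag{9}$$
Reading (9) backwards gives $\mu g+g_y-c(x+y)^{n-1}\in Ay$. Subtracting, we find $g^y-g_y\in yA+Ay$. By Lemma 4 (iii), $g=\delta_yH+r$, where $r$ is as in Lemma 5.

Put $K=\mu H-\frac cnT_n$. Since $\delta_yT_n=n\big((x+y)^{n-1}-y^{n-1}\big)$, equations (6) and (9) give
$$\delta_yK+L(r)\in yA.\tag{10}$$
By the first part of Lemma 5, $\delta_yK\in yA+Ay$. The coefficient of a word $w$ in $\delta_yK$ is a positive multiple of the coefficient of $tr(yw)$ in $K$. So no cyclic word in $K$ contains $xyx$, and Lemma 6 gives $K=0$. Then (10) and the second part of Lemma 5 give $r=0$.

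Thus $g=\delta_yH$. Put $h=\delta_xH$, which is Lie. By (5) and (6),
$$[x,h]+[y,g]=0,\qquad tr(h_xx+g_yy)=\mu H=\frac cnT_n,$$
which is (d). Moreover $L(g)=\delta_y(\mu H)=c(z^{n-1}-y^{n-1})$. Applying $\beta$, and then reading backwards, we obtain
$$E\psi=E'\psi=c(x^{n-1}-y^{n-1}).\tag{11}$$
By Lemma 1, this gives (c).

*(b) implies (c).* Let $\theta$ be the anti-automorphism of $A$ that exchanges $x$ and $y$. It preserves Lie polynomials and commutes with $E$. It exchanges the first two conditions of (4) and preserves the third. So it suffices to apply the previous implication to $\theta(\psi)$.

*(d) implies (c).* In the first equation of (1), the words that begin and end with $y$ give $g^y=g_y$. So $g=\delta_yH$ by Lemma 4 (ii). By (5), the Lie polynomial $h-\delta_xH$ commutes with $x$, so it is zero. By (1) and (6), $\mu H$ is a multiple of $T_n$, and $L(g)$ is a multiple of $(x+y)^{n-1}-y^{n-1}$. Lemmas 3 and 1 give (c).

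Finally, $h$ is determined by $g$, so $f\mapsto D_{g,h}$ is a linear bijection from the span of the solutions onto $\mathfrak{krv}$. Let $\sigma$ be the automorphism $x\mapsto z$, $y\mapsto-y$. Then $D_{g,h}=\sigma D_f\sigma^{-1}$, since both sides kill $z$ and send $y$ to $[y,g]$. The bracket of $\mathfrak{krv}$ therefore corresponds to the Poisson bracket. Elements of $\mathfrak{ds}$ satisfy (a) by definition. $\square$

## §3. The group version

We deduce Theorem 2 from Theorem 1 by correcting a known solution one degree at a time, as in [4] and [10]. For $\psi\in A$, let $d_\psi$ be the derivation $x\mapsto[\psi,x]$, $y\mapsto0$, and put
$$s_\psi(a)=d_\psi(a)+a\psi.$$
The operator $s_\psi$ commutes with left multiplication by $y$ and with right multiplication by $x$.

**Lemma 7.** *If $\psi$ satisfies (11), then $[E,s_\psi](a)=c\,(ax^{n-1}-y^{n-1}a)$ for all $a\in A$.*

Proof. Let $w$ be a word. Then $y\,s_\psi(w)\,x$ is the sum of the terms obtained from $ywx$ by replacing one factor $yx$ by $y\psi x$, or one factor $xy$ by $-x\psi y$. These replacements commute with the contractions of equal adjacent letters of $ywx$.

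By (2), the commutator therefore consists of the contractions inside the new factors. These are $\mu(y\psi x)=y\,\epsilon\,x$ and $-\mu(x\psi y)=-x\,\epsilon\,y$, where $\epsilon=c(x^{n-1}-y^{n-1})$. So $[E,s_\psi]=s_\epsilon$. The formula follows because $d_\epsilon(a)=-c\,[y^{n-1},a]$. $\square$

**Proof of Theorem 2.** Write $\hat A=R\langle\langle x,y\rangle\rangle$ and $\Phi=F(x,-y)$. Put
$$P_\Phi(t)=\sum_{k\ge2}(F|y_k)\,t^{k-1},\qquad N(\Phi)=E\Phi-P_\Phi(y)\,\Phi+\Phi\,P_\Phi(-x).$$
We have $F_*(x,-y)=G(y)\Phi$, where $G=1+O(y^2)$ and $G'=-P_\Phi G$. By (2), $E(G\Phi)=G\,E\Phi+G'\Phi$, so
$$G\,N(\Phi)=E(G\Phi)+G\Phi\,P_\Phi(-x).$$

Since $F$ is group-like and $(F|x)=0$, we have $\partial_xF_*=0$, and Lemma 1 applies to $F_*$. It shows that, after the substitution in (3), the coefficients of $(G\,N(\Phi))^{[d]}$ are
$$(-1)^{d+1}\big((F_*|y_k*w)-(F_*|y_k)(F_*|w)\big),$$
where $w$ runs over the $y$-words of depth $d$. Also, $F$ and $F_*$ agree on all words that do not begin with $yy$. Hence (A), (B), (C) are respectively equivalent to
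$$N(\Phi)\in y\hat A,\qquad N(\Phi)\in\hat Ax,\qquad N(\Phi)=0.$$

Assume one of the first two conditions. For each $n\ge3$ we construct a group-like series $\Phi_n$ that agrees with $\Phi$ in degrees $<n$ and satisfies $N(\Phi_n)=0$. This will prove $N(\Phi)=0$.

We may replace $R$ by the larger ring $(R\otimes_{\mathbb Q}\mathbb R)[\tau]/\big(\zeta(2)\tau^2-(F|y_2)\big)$. If $F_\zeta$ is the generating series of the real multiple zeta values, we can then take $\Phi_3=F_\zeta(\tau x,-\tau y)$.

Given $\Phi_n$, let $\psi$ be the degree $n$ part of $\Phi-\Phi_n$. It is a Lie polynomial, because both series are group-like. The degree $n-1$ part of $N(\Phi)=N(\Phi)-N(\Phi_n)$ is $E\psi$ plus a combination of $x^{n-1}$ and $y^{n-1}$. So $\psi$ satisfies one of the first two conditions of (4), with coefficients in $R$. These conditions are linear and defined over $\mathbb Q$. By the proof of Theorem 1, $\psi$ therefore satisfies (11), with $c=(\psi|x^{n-1}y)$ and with $c=0$ if $n$ is even.

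Put $\Phi_{n+1}=\exp(s_\psi)(\Phi_n)$. It is group-like, since $s_\psi$ is a coderivation, and it agrees with $\Phi$ in degrees $\le n$. In depth one it agrees with $\Phi_n+\psi$, so
$$P_{\Phi_{n+1}}(t)=P_{\Phi_n}(t)-ct^{n-1}.$$
The operator $[E,s_\psi]$ of Lemma 7 commutes with $s_\psi$. Hence
$$E\Phi_{n+1}=\big(P_{\Phi_n}(y)-cy^{n-1}\big)\Phi_{n+1}-\Phi_{n+1}\big(P_{\Phi_n}(-x)-cx^{n-1}\big).$$
As $n$ is odd or $c=0$, this says that $N(\Phi_{n+1})=0$. $\square$

**Proof of the Corollary.** Let $W$ be the span of the $y$-words, and let $W^0$ be the span of $1$ and the convergent words. The space $W^0$ is closed under $*$.

If $w$ is convergent or empty and $j\ge1$, then $y*(y^{j-1}w)$ equals $j\,y^jw$ plus words with fewer initial letters $y$. By induction on $j$, we get $W=W^0+y*W$.

The hypothesis contains (A), so by Theorem 2 the linear form $(F_*|\,\cdot\,)$ vanishes on the ideal $y*W$. Given $u,v\in W$, choose $u_0,v_0\in W^0$ congruent to them modulo this ideal. Since $F_*$ and $F$ agree on $W^0$,
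$$(F_*|u*v)=(F|u_0*v_0)=(F|u_0)(F|v_0)=(F_*|u)(F_*|v).$$

For the statement about $\mathfrak{ds}$, apply this to $F=1+\varepsilon f$ over $\mathbb Q[\varepsilon]/(\varepsilon^2)$, with $f$ homogeneous of degree $n$. Then $F_*-F$ is a multiple of $\varepsilon y^n$, and $y^n$ occurs in $u*v$ only if $u$ and $v$ are both powers of $y$. $\square$
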